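\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}

\newcommand{\pf}{\par\noindent$\vdash$\ \ \ }
\renewcommand{\qed}{{\nopagebreak\hfill$\dashv$\par\bigskip}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\D}{\mathcal D}

\title[Anti-realization for smooth dynamical systems]{Anti-realization results for smooth dynamical systems.\\ Gaussian systems without smooth models.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Von Neumann's 1932 paper \cite{vN} left two problems to ergodic theory. One is to classify measure preserving systems up to isomorphism. The other grew out of his guess that every measure preserving flow is isomorphic to a continuous one,
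\begin{quotation}
``\dots vielleicht sogar eine stetig-differentiierbare, oder gar eine mechanische''
\end{quotation}
(perhaps even to a continuously differentiable one, or to a mechanical one).

The first problem has no Borel solution, even for $C^\infty$ diffeomorphisms \cite{FW2}. Foreman and Gorodetski \cite{FG} proved the same for Smale's version of it, the classification up to topological conjugacy; see also \cite{Pe}. These theorems are proved by building arbitrary trees, graphs or sequences into diffeomorphisms. The second problem asks where that freedom ends, and it is the subject of this paper.

Here is the precise formulation. A \emph{smooth system} is a triple $(M,f,\mu)$, where $M$ is a compact smooth manifold of positive dimension, possibly with boundary, $f$ is a $C^{1+\alpha}$ diffeomorphism of $M$ for some $\alpha\in(0,1]$, and $\mu$ is an invariant probability measure that is absolutely continuous with respect to volume. A \emph{smooth model} of a transformation is a smooth system isomorphic to it. The realization problem asks which ergodic transformations have smooth models \cite{FW1}.

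Finite entropy is necessary \cite{Ku}. A recent preprint of OpenAI \cite{OA} shows that it is not sufficient: it constructs an ergodic transformation of entropy zero that has no $C^\infty$ model with a positive smooth density. Two questions then come to the fore. What property of smooth dynamics can be tested on a \emph{given} transformation? And does the test exclude any system from the classical families of ergodic theory? We answer both.

\subsection{Anti-realization: Main results}
Let $\sigma$ be a symmetric probability measure on $\mathbb R/\mathbb Z$. The \emph{Gaussian system} $G_\sigma$ is the shift of the centered stationary Gaussian process $(Y_t)_{t\in\mathbb Z}$ with $\E[Y_0Y_k]=\widehat\sigma(k)$. Our example is the Riesz product
\[
\sigma_*=\prod_{l=1}^\infty\Big(1+\frac{\cos(2\pi 3^{l-1}\theta)}{2\sqrt l}\Big)\,d\theta .
\]
In terms of the balanced ternary expansion $k=\sum_{l\ge1}\epsilon_l3^{l-1}$, with $\epsilon_l\in\{-1,0,1\}$, the covariance is
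\[
\E[Y_0Y_k]=\prod_{l:\ \epsilon_l\neq0}\frac1{4\sqrt l}.
\]
Two systems are \emph{disjoint} if their only joining is the product measure \cite{Fu}. Disjoint systems have no nontrivial common factor.

\begin{theorem}\label{t.main}
The Gaussian system $G_{\sigma_*}$ is mixing, has entropy zero, and is disjoint from every smooth system. In particular it has no smooth model in any dimension.
\end{theorem}

\begin{coro}\label{c.main}
Let $Y$ be the process above. None of the following is a factor of a smooth system:
\begin{enumerate}
\item the two-valued process $(\operatorname{sgn}Y_t)$;
\item the factor of $G_{\sigma_*}$ given by the even functions of $Y$, which has countable Lebesgue spectrum;
\item the time-one map of the Gaussian flow whose spectral measure is $\sigma_*$, viewed on $[-\frac12,\frac12]$.
\end{enumerate}
Hence that flow is not isomorphic to any $C^{1+\alpha}$ flow of a compact manifold with an absolutely continuous invariant probability measure.
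\end{coro}

Among Gaussian systems this behavior is the rule.

\begin{theorem}\label{t.generic}
For a residual set of symmetric probability measures $\sigma$, in the weak$^*$ topology, $G_\sigma$ is disjoint from every smooth system.
\end{theorem}

The existence of a zero entropy transformation without a smooth model is due to \cite{OA}; nothing from that paper is used here. The contributions of this paper are the obstruction in Theorem \ref{t.common}, the spectral test in Theorem \ref{t.test}, and their consequences above. To our knowledge, no Gaussian system of finite entropy was previously known to lack a smooth model. We do not characterize the transformations that have one.

Section \ref{s.smooth} proves Theorem \ref{t.common} and Section \ref{s.gauss} proves Theorem \ref{t.test}. The three statements above are deduced in Section \ref{s.riesz}. Section \ref{s.questions} lists some questions.

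\subsection{Impossibility results and common information}
To show that something cannot be smooth, one needs a restriction obeyed by all smooth systems at once. Ours concerns the way the past communicates with the future.

Let $(M,f,\mu)$ be a smooth system and let $\psi:M\to[-\frac12,\frac12]$ be Lipschitz. Choose $x$ with law $\mu$. Given $x$, choose independent signs $X_t\in\{\pm1\}$ with means $\psi(f^tx)$. We call the stationary process $X$ an \emph{observation} of the system. We write $H$ for Shannon entropy and $I$ for mutual information.

\begin{theorem}\label{t.common}
Let $X$ be an observation of a smooth system with bounded density. There are finite-valued random variables $W_j$, $j\geq2$, such that
\[
I\big(X_{[-2^j,0]};X_{[1,2^j]}\,\big|\,W_j\big)=O(j)
\qquad\text{and}\qquad
\sum_{j\ge2}\frac{H(W_j)}{2^j\log j}<\infty .
\]
\end{theorem}

Theorem \ref{t.precise} below covers unbounded densities. Thus a short message $W_j$ accounts for almost all the dependence between two neighboring blocks. Least sizes of such messages were studied by Wyner \cite{Wy} under the name \emph{common information}.

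For every finite-valued stationary process, the \emph{mutual} informations of neighboring blocks of length $2^j$, divided by $2^j$, are summable. But common information can be much larger than mutual information. For two Gaussian variables with a small correlation $a$, the first is of order $a$ and the second of order $a^2$. The process in Theorem \ref{t.main} exploits this gap: at each scale, its past and future are weakly correlated in a great many directions.

\subsection{Examples}
We recall some earlier results for comparison.

\medskip
\noindent{\bf Examples of successful realization:}

\smallskip
$\bullet$ Anosov and Katok \cite{AK} constructed weakly mixing diffeomorphisms of the disc, and smooth models of some Liouville rotations. Foreman and Weiss \cite{FW1} described symbolically a large class of systems realized by that method.

\smallskip
$\bullet$ Every ergodic transformation of finite entropy has a model that is a homeomorphism of the two-torus preserving area \cite{LT}.

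\smallskip
$\bullet$ If the manifold need not be compact, the entropy restriction disappears as well \cite{AOW}.

\medskip
\noindent{\bf Examples of anti-realization:}

\smallskip
Besides \cite{Ku} and \cite{OA}, there are the slow entropy obstructions of Katok and Thouvenot \cite{KT} for actions of $\mathbb Z^k$, $k\ge2$. In low dimensions there are restrictions coming from Denjoy's theorem and from Pesin theory. The smooth realization of Gaussian systems appears among the problems of Fayad and Katok \cite{FK}.

\subsection{Entropy and Gaussian inequalities}
Logarithms are natural, and $\KL$ is relative entropy. Besides the chain rule and the data processing inequality, we use the following standard facts.

\begin{description}
\item[Gibbs] For probability measures $P,Q$ and a function $F\ge0$,
\[\textstyle\int\log F\,dQ\le\KL(Q\|P)+\log\int F\,dP.\]
\item[Nelson \cite{Ne}] Let $(A_1,A_2)$ be a centered Gaussian pair of vectors. Suppose that every linear function of $A_1$ and every linear function of $A_2$ have correlation at most $\kappa$. Then for $F_1,F_2\ge0$,
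\[\E[F_1(A_1)F_2(A_2)]\le\|F_1(A_1)\|_{1+\kappa}\|F_2(A_2)\|_{1+\kappa}.\]
\item[Concentration {\cite[Theorem 5.5]{BLM}}] If $V$ is a centered Gaussian vector with covariance at most $\lambda\cdot\mathrm{Id}$ and $F$ is $\Lambda$-Lipschitz, then
\[\E\, e^{t(F(V)-\E F(V))}\le e^{t^2\Lambda^2\lambda/2}.\]
\item[Szeg\H o {\cite[Chapter 2]{Si}}] If $\nu$ is the sum of Lebesgue measure and a finite positive singular measure, then $\log\det\big(\widehat\nu(s-t)\big)_{s,t=1}^n=o(n)$.
\item[Gaussian systems \cite{CFS,dR}] $G_\sigma$ is mixing if $\widehat\sigma(k)\to0$, and has entropy zero if $\sigma$ is singular. Its $m$-th Wiener chaos has maximal spectral type $\sigma^{*m}$. The even chaoses span the even functions.
\end{description}

\subsection{The spectral test and Theorem \ref{t.main}}
For $j\ge2$ put $g_j=\lceil2^j/j^2\rceil$. Let $\kappa_j$ be the largest correlation between a linear combination of the $Y_t$ with $-2^{j+1}<t\le0$ and a linear combination of the $Y_t$ with $g_j<t\le g_j+2^{j+1}$. Put
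\[
S(n)=\sum_{|k|<n}\widehat\sigma(k)^2 .
\]

\begin{theorem}\label{t.test}
Suppose that $\sigma$ is singular and that, for some $0\le\gamma<\beta$,
\[
\kappa_j=O(j^{-\beta})\qquad\text{and}\qquad S(2^j)=O(j^{\gamma}).
\]
Then $G_\sigma$ is disjoint from every smooth system.
\end{theorem}

We will see that $\sigma_*$ passes this test with $\beta=\frac13$ and $\gamma=\frac18$.

\section{Smooth systems}\label{s.smooth}

Here we prove Theorem \ref{t.common}. We begin with an informal description.

Break an orbit segment in the middle, allowing a jump of size $\delta$. Among broken orbits, the past and the future are essentially independent once we know the place of the jump to within $\delta$. That knowledge costs about $\log(1/\delta)$ in entropy. If $\delta$ is small compared with the shadowing constant of the segment, then broken orbits and true orbits have comparable statistics. It remains to estimate the shadowing constants, and this is done by a telescoping sum of determinants.

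The argument may be seen as a finite-time version of the local product structure used to prove the Bernoulli property \cite{OW}, with no hyperbolicity assumed. The use of a right inverse of the linearized orbit equation comes from finite-time shadowing theory \cite{CP}. The telescoping is akin to the entropy decrement argument \cite{Ta}.

Fix a smooth system, with $d=\dim M$ and $\mu=\rho\cdot\vol$, and an observation given by $\psi$. Place $M$ in a closed Riemannian manifold $\widehat M$ of dimension $d$ (its double, if $\partial M\neq\emptyset$). Extend $f$ to a $C^{1+\alpha}$ embedding of a neighborhood $U$ of $M$, with uniform bounds and with $\|Df^{\pm1}\|\le L$. Extend $\psi$ to a Lipschitz map $\widehat M\to[-\frac12,\frac12]$. The letters $c,C$ denote positive constants depending only on these data.

\subsection{Shadowing constants}
For $x\in M$ and $N\ge1$ define
\[
\D_{x,N}:\bigoplus_{t=0}^NT_{f^tx}M\to\bigoplus_{t=1}^NT_{f^tx}M,
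\qquad(\D_{x,N}v)_t=v_t-Df(f^{t-1}x)v_{t-1}.
\]
Let $\Gamma_N(x)=\D_{x,N}\D_{x,N}^*$. Let $s_N(x)$ be the minimum of $1$ and the square root of the least eigenvalue of $\Gamma_N(x)$. Put
\[
b_N=\int\log\frac1{s_N}\,d\mu .
\]

\begin{lemma}\label{l.sum}
We have $s_N\ge(1+L)^{-N}$, and $\displaystyle\sum_{j\ge2}\frac{b_{2^j}}{2^j\log j}<\infty$.
\end{lemma}

\pf Solving $\D_{x,N}v=e$ recursively from $v_0=0$ gives a right inverse of norm at most $1+L+\dots+L^{N-1}\le(1+L)^N$. This is the first claim.

Put $\Phi_N=\log\det\Gamma_N$. In orthonormal frames $\D_{x,N}$ has a maximal minor equal to $1$, so $\Phi_N\ge0$ by the Cauchy--Binet formula.

Suppose $\ell$ divides $N$. The matrices $\Gamma_\ell(f^{i\ell}x)$, $0\le i<N/\ell$, are diagonal blocks of $\Gamma_N(x)$. Let $\Gamma^0$ be the block diagonal matrix that they form. The positive definite matrix $(\Gamma^0)^{-1/2}\Gamma_N(x)(\Gamma^0)^{-1/2}$ has size $q=dN$, trace $q$, and determinant $e^{-\Delta}$, where
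\[
\Delta=\sum_{i<N/\ell}\Phi_\ell(f^{i\ell}x)-\Phi_N(x).
\]
The inequality of arithmetic and geometric means gives $\Delta\ge0$. It also shows that any $q-1$ of the eigenvalues have product at most $e$. So the least eigenvalue is at least $e^{-\Delta-1}$. Since $\Gamma^0\ge(1+L)^{-2\ell}$,
\begin{equation}\label{e.defect}
\log\frac1{s_N(x)}\le\ell\log(1+L)+\frac{\Delta+1}2 .
\end{equation}

Let $\phi_j=2^{-j}\int\Phi_{2^j}\,d\mu$. As $\mu$ is invariant and $\Delta\ge0$, the sequence $\phi_j$ is non-increasing. It is also non-negative. For large $j$, integrate \eqref{e.defect} with $N=2^j$ and $\ell=2^k$, where $k=j-\lceil2\log_2j\rceil$:
\[
\frac{b_{2^j}}{2^j}\le\frac C{j^2}+\sum_{k\le i<j}(\phi_i-\phi_{i+1}).
\]
A given $i$ occurs on the right for $O(\log i)$ values of $j$, all larger than $i$. After division by $\log j$, the sum over $j$ is therefore at most $C+C\sum_i(\phi_i-\phi_{i+1})<\infty$.\qed

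\subsection{Broken orbits}
Fix $n\ge2$ and $s\in(0,1]$. Let
\[
G=\{x\in M:s_{2n}(f^{-n}x)\ge s\},\qquad r=c_0(s/n)^{1/\alpha},\qquad\delta=sr/8,
\]
where $c_0$ is a small constant. We consider sequences in $\widehat M$ indexed by $[-n,n]$, with the metric $\dist(\mathbf y,\mathbf z)=\big(\sum_td(y_t,z_t)^2\big)^{1/2}$. Whenever they are defined, put
\[
O(y)=(f^ty)_{|t|\le n},\qquad O(y,y')=(f^{-n}y,\dots,f^{-1}y,\,y,\,y',\,fy',\dots,f^{n-1}y').
\]
For $x\in G$ let
\begin{align*}
B(x)&=\{y:\dist(O(y),O(x))<r\},\\
B'(x)&=\{(y,y'):\dist(O(y,y'),O(x))<r/2,\ \ d(fy,y')<2\delta\}.
\end{align*}

\begin{lemma}\label{l.volume}
If $c_0$ is small enough, then $(\vol\times\vol)(B'(x))\ge c\,\delta^d\vol(B(x))$ for all $x\in G$.
\end{lemma}

\pf Use exponential charts at the points $x_t=f^tx$. In these charts $f$ becomes a sequence of injective maps $F_t$ with
\[
F_t(0)=0,\qquad DF_t(0)=Df(x_t),\qquad\|DF_t(v)-DF_t(0)\|\le C|v|^\alpha.
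\]
Let $\mathcal V=\bigoplus_{|t|\le n}T_{x_t}M$. On the ball $\{|v|<r\}$ of $\mathcal V$ define
\[
\mathcal E(v)=\big(v_t-F_{t-1}(v_{t-1})\big)_{-n<t\le n}.
\]
Its derivative at $0$ is $\D=\D_{f^{-n}x,2n}$. Let $P$ be the orthogonal projection onto the $d$-dimensional space $\ker\D$, and let $\D^+=\D^*(\D\D^*)^{-1}$. Then $\|\D^+\|\le1/s$ and $P+\D^+\D=\mathrm{Id}$. Put
\[
\Psi(v)=Pv+\D^+\mathcal E(v),\qquad\Theta(v)=(v_0,\mathcal E(v)).
\]

For small $c_0$ we have $\|D\Psi(v)-\mathrm{Id}\|\le Cr^\alpha/s\le1/(10\dim\mathcal V)$. So $\Psi$ is injective and its Jacobian lies in $[\frac12,2]$. Also $\Psi(0)=0$. By the contraction principle on the closed ball of radius $r/3$,
\begin{equation}\label{e.onto}
\Psi(\{|v|<r/2\})\supseteq\{|v|\le r/4\}.
\end{equation}

The map $\Theta$ is injective because the $F_t$ are. Its Jacobian is $\prod_{t<0}|\det DF_t(v_t)|$. Since $nr^\alpha\le c_0^\alpha$, this is within a factor $2$ of its value at $0$.

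It follows that $(v_0,\mathcal E(v))\mapsto(Pv,\mathcal E(v))$ is an injective $C^1$ map, whose Jacobian is within a factor $4$ of a constant $\mathcal J=\mathcal J(x)>0$. This map preserves the second coordinate. So for each fixed $e$, the map $v_0\mapsto Pv$ along the level set $\{\mathcal E=e\}$ is injective, with Jacobian in $[\mathcal J/4,4\mathcal J]$.

For $e=0$, the domain of this map is $B(x)$, read in the chart at $x$. Its image lies in the ball of radius $r$ in $\ker\D$. Hence $\vol(B(x))\le Cr^d/\mathcal J$.

Now let $e$ have only one nonzero component, $e_1$, with $|e_1|<\delta$. Then $|\D^+e|\le r/8$. By \eqref{e.onto}, for every $z\in\ker\D$ with $|z|\le r/8$ there is $v$ with $|v|<r/2$ and $\Psi(v)=z+\D^+e$. That is, $Pv=z$ and $\mathcal E(v)=e$. The corresponding points $v_0$ fill a set of measure at least $cr^d/\mathcal J$. Each such $v$ is the broken orbit of a pair in $B'(x)$, with coordinates $v_0$ and $v_1=F_0(v_0)+e_1$. The map $(v_0,e_1)\mapsto(v_0,v_1)$ preserves Lebesgue measure. Integrating over $e_1$ gives $(\vol\times\vol)(B'(x))\ge c\,\delta^dr^d/\mathcal J$.\qed

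For a sequence $\mathbf y$ and a word $\xi\in\{\pm1\}^{[-n,n]}$ put
\[
p_{\mathbf y}(\xi)=\prod_{|t|\le n}\frac{1+\xi_t\psi(y_t)}2 .
\]
By a \emph{product measure} on words we mean one under which $\xi_{[-n,0]}$ and $\xi_{[1,n]}$ are independent.

\begin{prop}\label{p.dom}
For each $k\in[-n,n]$ there is a convex combination $Q$ of at most $(Cn/s)^C$ product probability measures such that, for all words $\xi$,
\[
\int_Gp_{O(x)}(\xi)\,|\det Df^k(x)|\,d\!\vol(x)\le C\,Q(\xi).
\]
\end{prop}

\pf Choose a maximal set of points $x^i\in G$ whose orbits are at mutual distance at least $r$. The sets $B(x^i)$ cover $G$, and the sets $B'(x^i)$ are pairwise disjoint. Put
\[
\omega(y,y')=\begin{cases}|\det Df^k(y)|&\text{if }k\le0,\\|\det Df^{k-1}(y')|&\text{if }k\ge1.\end{cases}
\]
The integrand of the proposition on $B(x^i)$, and the function $p_{O(y,y')}(\xi)\,\omega(y,y')$ on $B'(x^i)$, are both within a factor $C$ of $p_{O(x^i)}(\xi)|\det Df^k(x^i)|$. Indeed, we are comparing products of $O(n)$ factors, each of which changes by $1+O(r^\alpha)$. When $k\ge1$ there is also the single bounded factor $|\det Df(x^i)|$. By Lemma \ref{l.volume}, the integral is at most
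\begin{equation}\label{e.broken}
C\delta^{-d}\iint_{d(fy,y')<2\delta}p_{O(y,y')}(\xi)\,\omega(y,y')\,dy\,dy',
\end{equation}
where the integrand is $0$ if $O(y,y')$ is undefined.

Take a maximal $\delta$-separated subset of $\widehat M$, and let $\Omega_1,\Omega_2,\dots$ be the balls of radius $3\delta$ around its points. There are at most $C\delta^{-d}\le(Cn/s)^C$ of them, and each point lies in at most $C$ of them. The domain of integration in \eqref{e.broken} is covered by the rectangles $f^{-1}\Omega_i\times\Omega_i$.

The integrand is a function of $(y,\xi_{[-n,0]})$ times a function of $(y',\xi_{[1,n]})$. So each rectangle contributes a multiple of a product measure. It remains to bound the total mass. Sum over $\xi$ and integrate out the variable on which $\omega$ does not depend; this gives a factor at most $C\delta^d$. The remaining integrals of $\omega$ have sum at most $C\vol(\widehat M)$, by bounded overlap and because iterates of $f$ are injective. Thus \eqref{e.broken} is dominated by a sum of product measures of total mass at most $C$. Normalize it to obtain $Q$.\qed

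\subsection{Construction of the message}
Fix $R>0$; constants may now depend on $R$. Call a time $t$ \emph{regular} for $x$ if $\rho(f^tx)\le R$. Write $X^-=X_{[-n,0]}$ and $X^+=X_{[1,n]}$.

\begin{theorem}\label{t.precise}
For every $n\ge2$ there is a finite-valued random variable $W$, defined jointly with $(x,X)$, with the following properties. It takes a distinguished value $*$ exactly when $[-n,n]$ contains no regular time, and
\[
H(W)\le C(b_{2n}+\log n),\qquad\sum_{w\ne*}\Pro(W=w)\,I(X^-;X^+\mid W=w)\le C\log n .
\]
\end{theorem}

If $\rho\le R$, the value $*$ does not occur. So Theorem \ref{t.common} follows from this statement and Lemma \ref{l.sum}.

\medskip
\pf If $[-n,n]$ contains a regular time, let $k$ be the first one, and let $m=\lceil-\log s_{2n}(f^{-n}x)\rceil$. By Lemma \ref{l.sum} the number $\mathcal N$ of possible pairs $(k,m)$ is at most $Cn^2$.

Invariance of $\mu$ gives $\rho(x)=\rho(f^kx)|\det Df^k(x)|$ almost everywhere. This is at most $R|\det Df^k(x)|$ when $k$ is regular. Apply Proposition \ref{p.dom} with $s=e^{-m}$. It gives
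\[
\Pro(k,m,\xi)\le C\,Q_{k,m}(\xi),\qquad Q_{k,m}=\sum_iq_{k,m,i}\,\pi_{k,m,i},
\]
where the $\pi$'s are product probability measures, $\sum_iq_{k,m,i}=1$, and $i$ takes at most $(Cne^m)^C$ values.

Given $(k,m)$ and the observed word $\xi$, choose $i$ with probability $q_{k,m,i}\pi_{k,m,i}(\xi)/Q_{k,m}(\xi)$. Put $W=(k,m,i)$. Then
\[
H(W)\le\log(\mathcal N+1)+C\,\E[\log(Cn)+m]\le C(b_{2n}+\log n).
\]

For $w\ne*$ we have $\Pro(W=w,\xi)\le Cq_w\pi_w(\xi)$. The mutual information of a pair is at most its relative entropy with respect to any product measure. Hence
\[
I(X^-;X^+\mid W=w)\le\log\frac{Cq_w}{\Pro(W=w)}.
\]
Since $\sum_wq_w=\mathcal N$, Jensen's inequality bounds the weighted sum by $\log(C\mathcal N)+1$.\qed

\section{Gaussian systems}\label{s.gauss}

Here we prove Theorem \ref{t.test}. An isomorphism is only measurable, so Theorem \ref{t.precise} cannot be applied to $Y$ itself. We apply it to an observation $X$ that is correlated with $Y$, and follow the information that $X$ carries about $Y$ as the length of the blocks doubles.

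Per unit of time, this information tends to zero, because $\sigma$ is singular. It can decrease only through dependence between the two halves of $X$, and that dependence passes through the message $W$. The key point is that only a fraction $\kappa_j$ of the message can contribute to the decrease. The total loss is then too small for the information to disappear.

Conditioning on a variable of small entropy to obtain near independence is a familiar device; see for instance \cite{Au}.

\subsection{The doubling inequality}

\begin{lemma}\label{l.double}
Let $A=(A_1,A_2)$ be a centered Gaussian pair as in Nelson's inequality, with constant $\kappa$. Let $B=(B_1,B_2)$ and $W$ be finite-valued random variables on the same probability space. Then
\[
I(A;B)\ge I(A_1;B_1)+I(A_2;B_2)-\kappa H(W)-I(B_1;B_2\mid W).
\]
\end{lemma}

\pf The statement involves only the laws of $(A,B)$ and of $(B,W)$. So we may assume that $A$ and $W$ are conditionally independent given $B$. Then
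\[
I(A;B)=I(A;B,W)=I(A;W)+I(A;B\mid W).
\]
Since $H(B\mid A,W)\le H(B_1\mid A_1,W)+H(B_2\mid A_2,W)$,
\[
I(A;B\mid W)\ge I(A_1;B_1\mid W)+I(A_2;B_2\mid W)-I(B_1;B_2\mid W).
\]
Also $I(A_i;B_i\mid W)\ge I(A_i;B_i)-I(A_i;W)$. As $I(A;W)\le H(W)$, it suffices to show
\begin{equation}\label{e.hyper}
I(A_1;W)+I(A_2;W)\le(1+\kappa)\,I(A;W).
\end{equation}

This is the entropy form of Nelson's inequality (compare \cite{CC}). Let $P$ be the law of $A$, let $Q$ be its law given $W=w$, and let $P_i,Q_i$ be the marginals. Put $F_i=(dQ_i/dP_i)^{1/(1+\kappa)}$. Nelson's inequality gives $\int F_1F_2\,dP\le1$. The Gibbs inequality then gives
\[
\KL(Q_1\|P_1)+\KL(Q_2\|P_2)\le(1+\kappa)\KL(Q\|P).
\]
Averaging over $w$ yields \eqref{e.hyper}.\qed

\subsection{Initial choices}
Suppose that $G_\sigma$ has a joining with $(M,f,\mu)$ that is not the product. Then there are a Lipschitz function $\psi:M\to[-\frac12,\frac12]$ and a Lipschitz function $h:\mathbb R^k\to[-1,1]$ with
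\[
\E\,h(Y_0,\dots,Y_{k-1})=0,\qquad\E[h(Y_0,\dots,Y_{k-1})\psi(x)]=3\eta>0.
\]
(To make the window of $h$ start at $0$, compose $\psi$ with a power of $f$.) Choose $\Lambda\ge1$ with $\Lambda\ge\sqrt k\,\mathrm{Lip}(h)$. Choose $R$ with $\mu(\rho>R)\le\eta$, and put $\tau=\eta/(8\Lambda)$.

Let $X$ be the observation given by $\psi$, its signs being chosen independently given $(Y,x)$. Let $(Z_t)$ be standard Gaussian variables, independent of each other and of everything else, and put $Y'=Y+\tau Z$. For a finite interval $T$ of times define
\[
\widetilde X_T=\begin{cases}X_T&\text{if $T$ contains a regular time,}\\(0,\dots,0)&\text{otherwise.}\end{cases}
\]
The quantity we follow is
\[
J(n)=I\big(Y'_{[1,n]};\widetilde X_{[1,n]}\big).
\]
By stationarity, any interval of length $n$ gives the same number. Let $\Sigma_n$ be the covariance matrix of $Y_{[1,n]}$. From now on, constants may depend on all of these choices.

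\subsection{The information disappears, but slowly}

\begin{lemma}\label{l.zero}
$J(n)=o(n)$.
\end{lemma}

\pf The noise $Z$ is independent of $(Y,\widetilde X)$. So data processing gives
\[
J(n)\le I(Y'_{[1,n]};Y_{[1,n]})=\tfrac12\log\det(\mathrm{Id}+\tau^{-2}\Sigma_n).
\]
Apply Szeg\H o's theorem to the sum of Lebesgue measure and $\tau^{-2}\sigma$.\qed

\begin{lemma}\label{l.lower}
$J(n)\ge cn/S(n)$ for all large $n$.
\end{lemma}

\pf We omit the subscript $[1,n]$. For $y\in\mathbb R^n$ and $\xi\in[-1,1]^n$ put
\[
F(y,\xi)=\sum_{t=1}^{n-k+1}\xi_t\,h(y_t,\dots,y_{t+k-1}).
\]
This function is $\Lambda\sqrt n$-Lipschitz in $y$, and $\E F(Y,\xi)=0$ for each fixed $\xi$. We have $\E F(Y,X)=3\eta(n-k+1)$ and $\Pro(\widetilde X\ne X)\le\eta$. Hence $\E F(Y,\widetilde X)\ge\eta n$ for large $n$.

Let $\lambda=S(n)/\tau^2$. Let $\Pi$ be the spectral projection of $\Sigma_n$ for the eigenvalues that are at most $\lambda$, and put $V=\Pi Y'$. The covariance of $V$ is at most $\lambda+\tau^2\le2\lambda$. Since $\operatorname{tr}\Sigma_n^2\le nS(n)$,
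\[
\E|Y-V|^2\le\lambda^{-1}\operatorname{tr}\Sigma_n^2+\tau^2n\le2\tau^2n .
\]
So replacing $Y$ by $V$ changes the expectation of $F$ by at most $\sqrt2\Lambda\tau n\le\eta n/4$, whether the second argument is fixed or random. With $m(\xi)=\E F(V,\xi)$, this gives
\[
\E[F(V,\widetilde X)-m(\widetilde X)]\ge\eta n/2 .
\]

Apply the Gibbs inequality to the law of $(V,\widetilde X)$ and the product of its marginals, with the function $e^{t(F-m)}$. Together with Gaussian concentration, it gives, for $t>0$,
\[
t\eta n/2\le I(V;\widetilde X)+t^2\Lambda^2\lambda n .
\]
Take $t=\eta/(4\Lambda^2\lambda)$. Then $J(n)\ge I(V;\widetilde X)\ge\eta^2n/(16\Lambda^2\lambda)$.\qed

\subsection{Smoothness forces it to disappear quickly}
Define $n_2=4$ and $n_{j+1}=2n_j+g_j$. Since $\sum_{j\ge2}g_j/2^{j+1}<1$, we have $2^j\le n_j\le2^{j+1}$.

\begin{lemma}\label{l.step}
$J(n_{j+1})\ge2J(n_j)-C\kappa_j\,b_{2^{j+3}}-Cj$.
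\end{lemma}

\pf Consider the intervals
\[
T_1=(-n_j,0],\qquad T_2=(g_j,g_j+n_j],\qquad T=(-n_j,g_j+n_j].
\]
The last has length $n_{j+1}$ and lies in $[-n,n]$, where $n=2^{j+2}$. Put $A_i=Y'_{T_i}$ and $B_i=\widetilde X_{T_i}$. Let $\chi_i\in\{0,1\}$ record whether $T_i$ contains a regular time. Adding independent noise does not increase correlations, so Lemma \ref{l.double} applies with $\kappa=\kappa_j$.

Take $W$ from Theorem \ref{t.precise} for this $n$. When $W=*$, both $B_1$ and $B_2$ are zero. In any case $B_1$ is a function of $(X^-,\chi_1)$ and $B_2$ is a function of $(X^+,\chi_2)$. Therefore
\[
I(B_1;B_2\mid W)\le C\log n+2\log2\le Cj .
\]
Lemma \ref{l.double} now gives
\[
I(A;B)\ge2J(n_j)-C\kappa_j(b_{2^{j+3}}+j)-Cj .
\]
Finally, $B$ is a function of $(\widetilde X_T,\chi_1,\chi_2)$. Hence $I(A;B)\le J(n_{j+1})+2\log2$.\qed

\noindent{\bf Proof of Theorem \ref{t.test}.} Divide the inequality of Lemma \ref{l.step} at stage $i$ by $2^{i+1}$ and sum over $i\ge j$. By Lemma \ref{l.zero}, $J(n_i)/2^i\to0$. So, by Lemma \ref{l.sum},
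\[
\frac{J(n_j)}{2^j}\le C\sum_{i\ge j}\Big((\kappa_i\log i)\frac{b_{2^{i+3}}}{2^i\log i}+\frac i{2^i}\Big)=O(j^{-\beta}\log j).
\]
Lemma \ref{l.lower} gives $J(n_j)/2^j\ge c/S(2^{j+1})\ge cj^{-\gamma}$ for large $j$. This is impossible, since $\gamma<\beta$. So the product is the only joining.\qed

\section{Riesz products}\label{s.riesz}

\subsection{A dense family of examples}
Put $a_l=1/(2\sqrt l)$, $u_l(\theta)=\cos(2\pi3^{l-1}\theta)$, and $N_K=(3^K-1)/2$. Let $l_0\ge0$. Let $P_{l_0}$ be a strictly positive even trigonometric polynomial with mean $1$ and degree at most $N_{l_0}$. For $K>l_0$ define
\[
P_K=P_{l_0}\prod_{l_0<l\le K}(1+a_lu_l).
\]
Then $P_K$ has degree at most $N_K$. The frequencies of $P_{K+1}-P_K$ lie in the two disjoint intervals $\pm3^K+[-N_K,N_K]$, and these miss $[-N_K,N_K]$. So $P_K\,d\theta$ converges to a symmetric probability measure $\sigma$ with
\begin{equation}\label{e.coeff}
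\widehat\sigma(k)=\widehat{P_K}(k)\qquad\text{for }|k|\le N_K .
\end{equation}
The choice $l_0=0$, $P_0=1$ gives $\sigma_*$. By Fej\'er's theorem and \eqref{e.coeff}, the measures obtained in this way are weak$^*$ dense among the symmetric probability measures.

\begin{prop}\label{p.riesz}
Each such $\sigma$ is singular and satisfies
\[
\widehat\sigma(k)\to0,\qquad S(2^j)=O(j^{1/8}),\qquad\kappa_j=O(j^{-1/2}\log j).
\]
\end{prop}

\pf For $N_K<|k|\le N_{K+1}$ and $K\geq l_0$ we have $|\widehat\sigma(k)|\le a_{K+1}/2$. So $\widehat\sigma(k)\to0$. Disjointness of the frequencies gives
\[
\sum_{|k|\le N_K}\widehat\sigma(k)^2=\|P_{l_0}\|_2^2\prod_{l_0<l\le K}\Big(1+\frac1{8l}\Big)=O(K^{1/8}),
\]
which is the bound on $S$.

Singularity is classical, and we recall the proof. The functions $u_l$, $l>l_0$, are uncorrelated both for Lebesgue measure and for $\sigma$. Their means are $0$ and $a_l/2$ respectively. Put $v_K=\sum_{l_0<l\le K}a_l^2$, so that $v_K\to\infty$. The function $\sum_{l_0<l\le K}a_lu_l$ has means $0$ and $v_K/2$ for the two measures, and variance at most $v_K$ for both. By Chebyshev's inequality, the set where it exceeds $v_K/4$ has Lebesgue measure tending to $0$ and $\sigma$-measure tending to $1$.

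Now let $j$ be large. Let $K'$ be the largest integer with $N_{K'}\le g_j$, and let $K$ be the least integer with $N_K\ge2^{j+3}$. Then $K'\ge j/2$ and $K-K'=O(\log j)$. Hence
\[
\|P_K/P_{K'}-1\|_\infty\le\varepsilon:=\prod_{K'<l\le K}(1+a_l)-1=O(j^{-1/2}\log j).
\]
The linear combinations in the definition of $\kappa_j$ correspond to trigonometric polynomials $p,q$ with frequencies in the two given intervals. By \eqref{e.coeff}, their variances and covariance can be computed with $P_K\,d\theta$ in place of $\sigma$. All frequencies of $p\bar q$ exceed $g_j$ in modulus, so $\int p\bar qP_{K'}\,d\theta=0$. Therefore
\[
\Big|\int p\bar q\,d\sigma\Big|\le\varepsilon\int|p||q|P_{K'}\,d\theta\le\frac\varepsilon{1-\varepsilon}\int|p||q|P_K\,d\theta\le\frac\varepsilon{1-\varepsilon}\|p\|_{L^2(\sigma)}\|q\|_{L^2(\sigma)} .
\]
This is the bound on $\kappa_j$.\qed

By Theorem \ref{t.test}, each of these $G_\sigma$ is disjoint from every smooth system. It is also mixing and has entropy zero. This proves Theorem \ref{t.main}.

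\medskip
\noindent{\bf Proof of Corollary \ref{c.main}.} The first two systems are nontrivial factors of $G_{\sigma_*}$, and the third has $G_{\sigma_*}$ as a factor. Theorem \ref{t.main} therefore applies to all three.

The spectrum in (2) is computed as in Newton and Parry \cite{NP}. We have $\sum_k\widehat{\sigma_*}(k)^4<\infty$, so $\sigma_*^{*2}$ is absolutely continuous. For $m\ge4$, the measure $\sigma_*^{*m}$ is the Riesz product with coefficients $2(4\sqrt l)^{-m}$. These are summable and less than $1$, so its density is continuous and positive. Thus all nonconstant even chaoses have absolutely continuous spectrum, and infinitely many have Lebesgue maximal spectral type.\qed

\subsection{The generic Gaussian system}
\noindent{\bf Proof of Theorem \ref{t.generic}.} Let $\nu_\sigma$ be the law of $Y$ on $\mathbb R^{\mathbb Z}$. It depends weakly continuously on $\sigma$. Consider the following data:
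\begin{itemize}
\item a compact manifold $M$, one from each of the countably many diffeomorphism types, with a fixed Riemannian metric;
\item positive rationals $\alpha\le1$, $L$, $R$, $\varepsilon$;
\item a function $\psi$ from a countable dense subset of the unit ball of $C(M)$;
\item a function $h$ on $\mathbb R^{\mathbb Z}$ that is half the sine or cosine of a finite rational combination of the coordinates.
\end{itemize}
For each of these countably many choices, let $\mathcal F$ be the set of $\sigma$ for which there exist $f,\lambda,\mu_1$ as follows:
\begin{enumerate}
\item $f$ is a diffeomorphism of $M$, and $f^{\pm1}$ have $C^{1+\alpha}$ norm at most $L$;
\item $\lambda$ is a probability measure on $\mathbb R^{\mathbb Z}\times M$, invariant under the product of the shift and $f$, with first marginal $\nu_\sigma$;
\item $\mu_1\le R\cdot\vol$ is a measure of mass at least $1-\varepsilon$ that is dominated by the second marginal $\mu$ of $\lambda$;
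\item $\int(h-\int h\,d\nu_\sigma)\,\psi\,d\lambda\ge3\varepsilon$.
\end{enumerate}
If $G_\sigma$ is not disjoint from some smooth system, then $\sigma$ lies in one of these sets. It remains to show that each $\mathcal F$ is nowhere dense.

Suppose $\sigma_i\in\mathcal F$ and $\sigma_i\to\sigma$. By the Arzel\`a--Ascoli and Prokhorov theorems, a subsequence of the triples $(f,\lambda,\mu_1)$ converges, in $C^1$ and weakly. Conditions (1)--(4) pass to the limit. So $\mathcal F$ is closed.

Suppose that a measure $\sigma$ from Proposition \ref{p.riesz} belongs to $\mathcal F$. Since $f^{\pm1}$ preserve sets of zero volume, there is an invariant Borel set $M'\subseteq M$ such that $\mu|_{M'}$ is the absolutely continuous part of $\mu$. By (3), $\mu(M')\ge1-\varepsilon$. Restrict $\lambda$ to $\mathbb R^{\mathbb Z}\times M'$ and normalize. The first marginal is still $\nu_\sigma$, because $G_\sigma$ is ergodic. We obtain a joining of $G_\sigma$ with a smooth system, and by (4) it is not the product. This contradicts Theorem \ref{t.test}. So the closed set $\mathcal F$ misses a dense set.\qed

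\section{Open questions and conjectures}\label{s.questions}

\begin{enumerate}
\item For which Riesz products $\sigma$ does $G_\sigma$ have a smooth model? When the coefficients are a nonzero constant, Theorem \ref{t.test} does not apply. We conjecture that a model exists in that case.
\item Can the factor $\log j$ be removed from Theorem \ref{t.common}?
\item Lemma \ref{l.double} uses the Gaussian law only through \eqref{e.hyper}. Which Poisson suspensions, and which random walks in random scenery, can be excluded in the same way?
\item Is the set of ergodic transformations that have a smooth model a Borel set?
\end{enumerate}

\appendix
\section{Locations of notational definitions}
\begin{description}
\item[Section 1] smooth system, observation, $G_\sigma$, $\sigma_*$, $g_j$, $\kappa_j$, $S(n)$.
\item[Section 2] $\rho$, $\D_{x,N}$, $s_N$, $b_N$, $O(y,y')$, $B(x)$, $B'(x)$, $p_{\mathbf y}$, regular time, $W$.
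\item[Section 3] $Y'$, $\widetilde X_T$, $J(n)$, $\Sigma_n$, $n_j$.
\item[Section 4] $a_l$, $u_l$, $N_K$, $P_K$, $\nu_\sigma$.
\end{description}

\end{document}
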